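\documentclass[a4paper,12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=20mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,dsfont,hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\I}{\mathds 1}
\renewcommand{\d}{{\rm d}}
\newcommand{\e}{{\rm e}}
\newcommand{\vv}{\varepsilon}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\def\<{\langle}
\def\>{\rangle}
\renewcommand{\tilde}{\widetilde}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\allowdisplaybreaks

\title[Navier-Stokes equations with degenerate jump noise]{Exponential mixing of two-dimensional Navier-Stokes equations with degenerate jump noise}
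\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Navier-Stokes equations on the two-dimensional torus, at arbitrary viscosity, forced on finitely many Fourier modes (four suffice) by a pure jump L\'evy process. The L\'evy measure may be singular, purely atomic or non-symmetric. We require a lower bound on its truncated second moments, and that the noise can stay small with positive probability. By means of a coupling by reflection of the small jumps, we prove that there is a unique invariant probability measure. It attracts every solution exponentially fast if the large jumps have Gaussian tails, and polynomially fast if they have a moment of order greater than one. This extends the theorem of Hairer and Mattingly to jump noise, and covers all non-degenerate symmetric $\alpha$-stable noises with $\alpha\in(1,2)$.
\end{abstract}

\maketitle

\section{Introduction and main result}
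\subsection{Background}

In the statistical theory of two-dimensional turbulence, a fluid is stirred at random on a few large scales, and the nonlinearity carries the randomness to all other scales. The theory presumes that the fluid then has a single statistical equilibrium. For noise acting on sufficiently many modes, their number depending on the viscosity, this is well understood; see the monograph \cite{KS}. It is much harder when the forced modes are fixed and the viscosity is arbitrary. For Brownian forcing, that case was solved by Hairer and Mattingly, who proved uniqueness of the invariant measure in \cite{HM1} and exponential mixing in \cite{HM2}, building on the Malliavin calculus of \cite{MP}. Kuksin, Nersesyan and Shirikyan \cite{KNS} later treated bounded forces given by random series whose coefficients have Lipschitz densities.

A force consisting of independent impulses is described by a pure jump L\'evy process, and for such forces much less is known. The ergodicity result of \cite{DX} relies on a non-degenerate Brownian component. For $\alpha$-stable noise, the existence of invariant measures was obtained in \cite{DXZ}. The work closest to ours is due to Peng, Zhai and Zhang \cite{PZZ}. They proved uniqueness of the invariant measure for degenerate forcing by a subordinated Brownian motion, where the subordinator has infinite activity and an exponential moment. This noise is conditionally Gaussian, so Malliavin calculus is still available. As far as we know, two questions have remained open. Can a degenerate pure jump noise make the flow mix \emph{exponentially} fast? And does the Hairer-Mattingly theorem hold for jump noise with \emph{no Gaussian structure}, or with heavy tails? We answer both affirmatively.

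We first fix some notation. Let $\mathbb T^2=\R^2/(2\pi\Z)^2$, and let $H^s$ be the Sobolev space of real mean-zero functions on $\mathbb T^2$ with norm $\|f\|_s=\|(-\Delta)^{s/2}f\|_{L^2}$. Write $H=H^0$ and $\|\cdot\|=\|\cdot\|_0$. The velocity with vorticity $w$ is $\mathcal Kw=\nabla^\perp\Delta^{-1}w$, so that $\|w\|_{-1}=\|\mathcal Kw\|_{L^2}$ is the energy norm. The equation under consideration is
\begin{equation}\label{NS}
\d w_t=(\kappa\Delta w_t-\mathcal Kw_t\cdot\nabla w_t)\,\d t+Q\,\d L_t,\qquad w_0=x\in H,
\end{equation}
where $\kappa>0$, the map $Q:\R^m\to H$ is linear, and
$$
L_t=bt+\int_0^t\!\!\int_{\{|z|\le1\}}z\,\tilde N(\d s,\d z)+\int_0^t\!\!\int_{\{|z|>1\}}z\,N(\d s,\d z).
$$
Here $b\in\R^m$, $N$ is a Poisson random measure with intensity $\d s\,\nu(\d z)$, and $\tilde N$ is its compensated version. The law of $w_t$ is denoted by $P_t(x,\cdot)$.

Our starting point is the coupling used by Bao, Liu and Wang \cite{BLW} for one-dimensional conditional McKean-Vlasov jump diffusions; earlier forms of it appear in \cite{Wang,LMW}. Jumps that are small compared with the distance between two solutions are reflected, and all other jumps are shared. The noise then moves the distance as a non-negative martingale. Hence a concave function of the distance decreases, at a rate governed by the truncated second moment of $\nu$. No density is needed for this, and we shall use it in place of Malliavin calculus.

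\subsection{Main result}
For a unit vector $\theta\in\R^m$ and $\eta,r>0$, set
$$
\mathcal C(\theta,\eta)=\{z\ne0:|z-\<z,\theta\>\theta|\le\eta|z|\},\qquad
F_{\theta,\eta}(r)=\int_{\mathcal C(\theta,\eta)\cap\{|z|\le r\}}|z|^2\,\nu(\d z).
$$
Our hypotheses are the following.
\begin{enumerate}\it
\item[{\rm(${\bf H}_1$)}] The range of $Q$ is ${\rm span}\{\cos\<k,\cdot\>,\sin\<k,\cdot\>:k\in\mathcal Z_0\}$, where $\mathcal Z_0=-\mathcal Z_0$ is a finite subset of $\Z^2\setminus\{0\}$ which generates the group $\Z^2$ and contains two non-parallel vectors of different lengths.

\item[{\rm(${\bf H}_2$)}] Either {\rm(a)} there is a basis $\theta_1,\dots,\theta_m$ of unit vectors such that
\begin{equation}\label{F}
\lim_{r\downarrow0}r^{-2}F_{\theta_i,\eta}(r)=\infty\quad\text{for all }1\le i\le m\text{ and }\eta>0,
\end{equation}
or {\rm(b)} $L_t=W_{S_t}$, where $W$ is a standard Brownian motion in $\R^m$ and $S$ is an independent driftless subordinator with infinite L\'evy measure.

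\item[{\rm(${\bf H}_3$)}] $\P(\sup_{t\le1}|L_t|\le\eta)>0$ for every $\eta>0$.
\end{enumerate}

\begin{remark}
(${\bf H}_1$) is the condition of \cite{HM1}. It holds for $\mathcal Z_0=\{\pm(1,0),\pm(1,1)\}$ and does not involve $\kappa$. When $L$ has independent components with L\'evy measures $\nu_i$, condition \eqref{F} holds as soon as $r^{-2}\int_{\{|z|\le r\}}z^2\,\nu_i(\d z)\to\infty$ for each $i$. Alternative (b) is included in order to cover all the noises of \cite{PZZ}; in that case $\theta_1,\dots,\theta_m$ denotes the standard basis. (${\bf H}_3$) holds for every symmetric $L$. Indeed, with positive probability there is no jump larger than $\delta$, while the remaining jumps form an independent martingale whose variance tends to zero with $\delta$. Concrete noises are listed in Example \ref{exa}.
\end{remark}

For probability measures $\mu_1,\mu_2$ on $H$, let $\mathscr C(\mu_1,\mu_2)$ be the set of their couplings, and define
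$$
\mathcal W(\mu_1,\mu_2)=\inf_{\pi\in\mathscr C(\mu_1,\mu_2)}\int(1\wedge\|x-y\|_{-1})\,\pi(\d x,\d y).
$$

\begin{theorem}\label{thm}
Let $\kappa>0$ and assume $({\bf H}_1)$-$({\bf H}_3)$.
\begin{enumerate}
\item[{\rm(1)}] If $\int_{\{|z|>1\}}\e^{c|z|^2}\nu(\d z)<\infty$ for some $c>0$, then \eqref{NS} has a unique invariant probability measure $\mu$ on $H$, and there are $C,\lambda>0$ such that
$$
\mathcal W(P_t(x,\cdot),\mu)\le C\e^{\|x\|^2}\e^{-\lambda t},\qquad x\in H,\ t\ge0.
$$
\item[{\rm(2)}] If $\int_{\{|z|>1\}}|z|^q\,\nu(\d z)<\infty$ for some $q>1$, then \eqref{NS} has a unique invariant probability measure $\mu$ on $H$, and for every $0<s<\min\{q-1,q/2\}$ there is $C>0$ such that
$$
\mathcal W(P_t(x,\cdot),\mu)\le C(1+\|x\|)^q(1+t)^{-s},\qquad x\in H,\ t\ge0.
$$
\end{enumerate}
\end{theorem}

The next remark compares the theorem and its proof with earlier work.

\begin{remark}
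(1) {\it Framework.} Part (2) contains the uniqueness theorem of \cite{PZZ} and adds to it a rate faster than any power of $t$. It also applies to heavy-tailed noise and to noise that is not conditionally Gaussian. We know of no earlier exponential rate for \eqref{NS} at arbitrary viscosity.

(2) {\it Coupling construction.} The plan of cancelling a small initial discrepancy by perturbing the noise, using only approximate controllability of the linearised equation, comes from \cite{HM1,KNS}. Reading off Lie brackets from the discontinuities of the force is also in the spirit of \cite{KNS}. In those papers the perturbation is paid for by Gaussian integration by parts or by a change of density. Here it is produced by reflection. In \cite{BLW} the reflection acts on the distance between the solutions, which is impossible when the noise is degenerate. We let it act instead on the gap between the actual and the desired difference of the two \emph{noises}.

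(3) {\it Moments.} The estimates of \cite{HM1,HM2} rest on the integrability of $\exp(a\|w_t\|^2)$. A L\'evy process with jumps, even bounded ones, has no such moment \cite[Theorem 26.1]{Sato}. We use a Lyapunov function of order $\|w\|(\log\|w\|)^{1/2}$. It is large enough to control the separation of solutions, and small enough to have exponential moments in case (1).
\end{remark}

The paper proceeds as follows. Section \ref{sec2} contains the pathwise estimates, the controllability of the linearised equation and the coupling by reflection. In Section \ref{sec3} we combine them into a contraction estimate for nearby solutions and deduce Theorem \ref{thm}.

\section{Preliminaries}\label{sec2}
Throughout this section $({\bf H}_1)$ and $({\bf H}_2)$ are in force. Let $\mathbb D$ be the Skorokhod space of c\`adl\`ag paths $\omega:[0,1]\to\R^m$ with $\omega_0=0$. For $h\in\mathbb D$ and $f:[0,1]\to H^{-1}$, put
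$$
\|h\|_\infty=\sup_{t\le1}|h_t|,\qquad \|h\|_*=|h_1|+\|h\|_{L^2(0,1)},\qquad
\tn{f}^2=\sup_{t\le1}\|f_t\|_{-1}^2+\int_0^1\|f_t\|^2\,\d t.
$$
The letter $C$ denotes constants that depend on $\kappa$, $Q$, the law of $L$ and the exponents under consideration. We shall use the functions
$$
\ell(w)=\sqrt{\log(\e+\|w\|^2)},\qquad V(w)=\psi(\e+\|w\|^2),\qquad U(w)=\psi(\e+\|w\|_1^2),
$$
where $\psi(u)=\sqrt{u\log u}$. Note that $1\le\ell\le V\le U$.

\subsection{Pathwise estimates}
Equation \eqref{NS} can be solved with any c\`adl\`ag path $\omega$ in place of $L$. Indeed, $v=w-Q\omega$ solves a Navier-Stokes equation with additional coefficients that are smooth in space and locally bounded in time. The Galerkin method gives a unique solution $v\in C([0,T];H)\cap L^2(0,T;H^1)$ for each $T$, and it is a Borel function of $(x,\omega)$; see \cite[Chapter 2]{KS}. Since $\<\mathcal Kw\cdot\nabla v,v\>=0$,
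\begin{equation}\label{en}
\frac12\frac{\d}{\d t}\|v_t\|^2+\kappa\|v_t\|_1^2\le C|\omega_t|(1+|\omega_t|+\|v_t\|)\|v_t\|.
\end{equation}
Thus $\sup_{t\le1}\|w_t\|$ and $\int_0^1\|w_t\|_1^2\,\d t$ are bounded in terms of $\|x\|$ and $\|\omega\|_\infty$. Moreover, for all sufficiently small $\eta>0$ and all $T>0$,
\begin{equation}\label{small}
\sup_{t\le T}|\omega_t|\le\eta\quad\Longrightarrow\quad\|w_T\|\le\e^{-\kappa T/2}\|x\|+C\eta.
\end{equation}
We write $\Phi(x,\omega)=w_1$.

\begin{lemma}\label{stab}
There is $C_0>0$ with the following property. Let $w,\tilde w$ be the solutions with data $(x,\omega),(\tilde x,\tilde\omega)\in H\times\mathbb D$, where $\|\tilde\omega-\omega\|_\infty\le1$. Then
$$
\tn{\tilde w-w}\le\e^{\Lambda(x,\omega)}\big(\|\tilde x-x\|_{-1}+\|\tilde\omega-\omega\|_\infty\big),\qquad
\Lambda(x,\omega):=C_0\int_0^1U(w_t)\,\d t.
$$
\end{lemma}

\begin{proof}
Set $D=\tilde\omega-\omega$, $u=\mathcal Kw$, $\tilde u=\mathcal K\tilde w$, $g=\mathcal KQD$ and $y=\tilde u-u-g$. The velocity form of the equation gives, with $L^2$ norms,
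$$
\frac12\frac{\d}{\d t}\|y\|^2+\kappa\|\nabla y\|^2
=\<\kappa\Delta g-(\tilde u\cdot\nabla)g-(g\cdot\nabla)u,y\>-\<(y\cdot\nabla)u,y\>.
$$
Since $\tilde u=u+y+g$ and $|D|\le1$, the first term on the right is at most $C(1+\|w\|)(\|y\|^2+|D|^2)$.

For the second term we argue as in \cite{BG}. Split $u=u^\flat+u^\sharp$ into frequencies at most $n=1+\|w\|_1$ and larger than $n$. The Cauchy-Schwarz inequality on the Fourier side yields
$$
\|\nabla u^\flat\|_{L^\infty}\le C\sqrt{\log(\e+n)}\,\|w\|_1\le CU(w),\qquad\|\nabla u^\sharp\|\le\|w\|_1/n\le1.
$$
By Ladyzhenskaya's inequality $\|y\|_{L^4}^2\le C\|y\|\|\nabla y\|$, it follows that
$$
|\<(y\cdot\nabla)u,y\>|\le CU(w)\|y\|^2+\frac\kappa2\|\nabla y\|^2.
$$
Hence $\frac{\d}{\d t}\|y\|^2+\kappa\|\nabla y\|^2\le CU(w)(\|y\|^2+\|D\|_\infty^2)$. Gr\"onwall's inequality proves the claim up to a constant factor. This factor is absorbed by enlarging $C_0$, because $U\ge1$.
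\end{proof}

\subsection{Controllability of the linearised equation}
Let $B(f,g)=-\mathcal Kf\cdot\nabla g-\mathcal Kg\cdot\nabla f$, so that the nonlinearity in \eqref{NS} is $\frac12B(w,w)$. As $B(f,g)=-{\rm curl\,div}(\mathcal Kf\otimes\mathcal Kg+\mathcal Kg\otimes\mathcal Kf)$, Ladyzhenskaya's inequality gives
\begin{equation}\label{bil}
\|B(f,g)\|_{-2}^2\le C\|f\|_{-1}\|f\|\|g\|_{-1}\|g\|,\qquad
\|B(f,g)\|_{L^2(0,1;H^{-2})}\le C\tn f\,\tn g.
\end{equation}
Consequently, if $\tn a<\infty$, the equation $\partial_t\zeta=\kappa\Delta\zeta+B(a,\zeta)+f$ is uniquely solvable in $C([0,1];H^{-1})\cap L^2(0,1;H)$. Testing it with $(-\Delta)^{-1}\zeta$ shows that
\begin{equation}\label{lin}
\tn\zeta\le C\e^{C\tn a^4}\big(\|\zeta_0\|_{-1}+\|f\|_{L^2(0,1;H^{-2})}\big).
\end{equation}
The same estimate holds on subintervals of $[0,1]$.

Fix $x_*\in H$ and $\omega\in\mathbb D$, let $w$ be the corresponding solution, and set $\mathcal A_tf=\kappa\Delta f+B(w_t,f)$. For $\xi\in H^{-1}$ and $h\in\mathbb D$, define the linear response
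$$
\mathcal R_\omega(\xi,h)=\zeta_1+Qh_1,\qquad\text{where}\quad\partial_t\zeta_t=\mathcal A_t(\zeta_t+Qh_t),\quad\zeta_0=\xi.
$$

\begin{lemma}\label{exp}
The operator $\xi\mapsto\mathcal R_\omega(\xi,0)$ is compact on $H^{-1}$. For each $M>0$ there is $C_M>0$ such that, whenever $\|x_*\|\le M$ and $\|\omega\|_\infty\le M$,
\begin{equation}\label{R1}
\|\mathcal R_\omega(\xi,h)\|_{-1}\le C_M(\|\xi\|_{-1}+\|h\|_*).
\end{equation}
Suppose in addition that $x,\xi\in H$, $\|x-x_*\|_{-1}\le1$, $\|\xi\|_{-1}\le1$, $\|h\|_\infty\le K$ and $0<(1+K)r\le1$. Then
\begin{equation}\label{R2}
\Big\|\frac{\Phi(x+r\xi,\omega+rh)-\Phi(x,\omega)}r-\mathcal R_\omega(\xi,h)\Big\|_{-1}
\le C_M(1+K)\big(\|x-x_*\|_{-1}+(1+K)r\big).
\end{equation}
\end{lemma}

\begin{proof}
Estimate \eqref{R1} follows from \eqref{en} and \eqref{lin}, since $\|\mathcal A_tQh_t\|_{-2}\le C(1+\|w_t\|)|h_t|$. For $h=0$, the map $\xi\mapsto\zeta$ is compact into $L^2(0,1;H^{-1})$ by the Aubin-Lions lemma. By \eqref{lin} on $[t,1]$, we have $\|\zeta_1\|_{-1}\le C_M\|\zeta_t\|_{-1}$ for all $t$. Hence $\xi\mapsto\zeta_1$ is compact.

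Let $w',w''$ be the solutions with data $(x,\omega)$ and $(x+r\xi,\omega+rh)$. Put $a=(w'+w'')/2$ and $g=(w''-w')/r$. Comparing both solutions with $w$ by Lemma \ref{stab}, we get
$$
\tn{a-w}\le C_M\big(\|x-x_*\|_{-1}+(1+K)r\big).
$$
The function $\zeta'=g-Qh$ satisfies $\partial_t\zeta'=\kappa\Delta g+B(a,g)$ and $\zeta_0'=\xi$, so $\tn g\le C_M(1+K)$ by \eqref{lin}. Finally, $\zeta'-\zeta$ vanishes at time zero and
$$
\partial_t(\zeta'-\zeta)=\mathcal A_t(\zeta'-\zeta)+B(a-w,g).
$$
Thus \eqref{R2} follows from \eqref{bil} and \eqref{lin}.
\end{proof}

Let $\mathscr H$ be the countable set of step functions
\begin{equation}\label{step}
h=\sum_{j=1}^na_j\theta_{i_j}\I_{[t_j,1]},\qquad a_j\in\mathbb Q\setminus\{0\},\quad t_j\in\mathbb Q,\quad0<t_1<\dots<t_n<1.
\end{equation}
Call $\omega\in\mathbb D$ \emph{rich} if, for all $i$ and all $\eta>0$, it has a jump belonging to $\mathcal C(\theta_i,\eta)$ in every open subinterval of $(0,1)$. Under either alternative of $({\bf H}_2)$ we have $\nu(\mathcal C(\theta_i,\eta))=\infty$. Therefore almost every path of $L$ is rich.

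\begin{proposition}\label{dense}
If $\omega$ is rich, then $\inf_{h\in\mathscr H}\|\mathcal R_\omega(\xi,h)\|_{-1}=0$ for all $x_*\in H$ and $\xi\in H^{-1}$.
\end{proposition}

\begin{proof}
Let $J_t:H^{-1}\to H^{-1}$ be the solution operator of $\partial_s\zeta=\mathcal A_s\zeta$ from time $t$ to time $1$. Then $\mathcal R_\omega(0,\theta\I_{[t,1]})=J_tQ\theta$. By linearity and \eqref{R1}, it suffices to show that the vectors $J_tQ\theta_i$, with $0<t<1$ and $1\le i\le m$, span a dense subspace of $H^{-1}$.

Let $\phi$ be a continuous linear functional that vanishes on all of them. Put $\phi_t=\phi\circ J_t$, and extend these functionals complex-linearly. For a mean-zero trigonometric polynomial $f$, the path $s\mapsto\mathcal A_sf$ is c\`adl\`ag in $H^{-1}$, and Duhamel's formula gives
\begin{equation}\label{duh}
\phi_t(f)=\phi(f)+\int_t^1\phi_s(\mathcal A_sf)\,\d s.
\end{equation}
The $\phi_t$ are uniformly bounded, so \eqref{duh} shows that $t\mapsto\phi_t$ is weakly continuous on $[0,1]$.

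Write $e_k=\e^{{\rm i}\<k,\cdot\>}$, and let $\mathcal Z$ be the set of $k\ne0$ such that $\phi_t(e_k)=0$ for all $t$. By the choice of $\phi$, we have $\mathcal Z_0\subset\mathcal Z$. Let $k\in\mathcal Z$. Since $e_k$ is an eigenfunction of $\Delta$, \eqref{duh} implies that $\phi_s(B(w_s,e_k))=0$ for almost every $s$. This function of $s$ is c\`adl\`ag, so it vanishes on $(0,1)$, and so do its jumps:
$$
\phi_s\big(B(Q(\omega_s-\omega_{s-}),e_k)\big)=0,\qquad0<s<1.
$$
Divide by $|\omega_s-\omega_{s-}|$, and let $s\to t$ along jumps whose directions tend to $\theta_i$ or $-\theta_i$. We obtain $\phi_t(B(Q\theta_i,e_k))=0$ for all $t$ and $i$. Therefore $\phi_t(B(e_j,e_k))=0$ for all $j\in\mathcal Z_0$. Now
$$
B(e_j,e_k)=-\<j^\perp,k\>\big(|j|^{-2}-|k|^{-2}\big)e_{j+k}.
$$
By induction, $\mathcal Z$ contains all the sets
$$
\mathcal Z_n=\{j+k:j\in\mathcal Z_0,\ k\in\mathcal Z_{n-1},\ \<j^\perp,k\>\ne0,\ |j|\ne|k|\},\qquad n\ge1.
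$$
Under $({\bf H}_1)$ one has $\bigcup_{n\ge0}\mathcal Z_n=\Z^2\setminus\{0\}$; see \cite[Corollary 4.5]{HM1}. Hence $\phi=\phi_1=0$.
\end{proof}

\subsection{Coupling by reflection}
For $\delta\in(0,1)$ we decompose $L=L^\delta+Z^\delta$ into independent L\'evy processes. In case (a) of $({\bf H}_2)$, $Z^\delta$ is the compensated sum of the jumps of size at most $\delta$. In case (b), it collects the jumps of $L$ at which $S$ jumps by at most $\delta$. It then has the law of $W_{S^\delta}$, where $S^\delta$ is the strictly increasing subordinator formed by these jumps of $S$. In both cases $\|Z^\delta\|_\infty\to0$ in probability as $\delta\to0$.

The next proposition says that two copies of $Z^\delta$ can be made to differ by approximately $rh$. It is essential that the error is measured through a concave function: the difference of the two copies has mean zero, so the statement would be false with exponent $1$ in place of $1/2$.

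\begin{proposition}\label{refl}
For every $h\in\mathscr H$ and $\vv>0$ there is $K>0$ with the following property. For every $\delta\in(0,1)$ and all sufficiently small $r>0$, there is a coupling $(Z,\tilde Z)$ of two copies of $(Z_t^\delta)_{t\le1}$ such that
$$
\|\tilde Z-Z\|_\infty\le Kr\quad\text{a.s.}\qquad\text{and}\qquad\E\big\|r^{-1}(\tilde Z-Z)-h\big\|_*^{1/2}\le\vv.
$$
\end{proposition}

\begin{proof}
Let $h$ be as in \eqref{step}. Fix $A\ge2$, and take $\beta>0$ so small that the intervals $I_j=(t_j,t_j+\beta]$ are disjoint subsets of $(0,1)$. Outside these intervals the two copies have the same increments.

{\it $(i)$ Construction on $I_j$ in case {\rm(a)}.}
Write $ra_j\theta_{i_j}=g\vartheta$ with $g=r|a_j|$ and $|\vartheta|=1$. Set
$$
E=\mathcal C(\theta_{i_j},A^{-2})\cap\{|z|\le g/(2A)\},\qquad F=\int_E|z|^2\,\nu(\d z).
$$
We take $r$ so small that $g/(2A)\le\delta$. By \eqref{F}, $g^2/F\to0$ as $r\to0$. Let $Z$ be built from $N$, and let $N'$ be an independent copy of $N$. For $t\ge t_j$, define
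$$
X_t=\int_{t_j}^t\!\int_Ez\,(\tilde N'-\tilde N)(\d s,\d z),\qquad G_t=g-\<\vartheta,X_t\>,\qquad X_t^\perp=X_t-\<\vartheta,X_t\>\vartheta,
$$
and
$$
T=(t_j+\beta)\wedge\inf\{t\ge t_j:G_t\notin(g/A,Ag)\text{ or }|X_t^\perp|\ge g\}.
$$
The second copy uses the atoms of $N'$ on $(t_j,T]\times E$, and those of $N$ elsewhere. In other words, mark the atoms of $N+N'$ with a sign according to their origin; we reflect the signs of the small atoms up to time $T$. This form of the reflection does not need $\nu$ to be symmetric.

The exchange is made on a predictable set. So the resulting point process still has compensator $\d s\,\nu(\d z)$, and is therefore a Poisson random measure \cite[Theorem II.4.8]{JS}. Thus $\tilde Z$ has the law of $Z$. The interval $I_j$ contributes $X_{t\wedge T}$ to $\tilde Z_t-Z_t$ for $t\ge t_j$.

{\it $(ii)$ Estimate of the gap.}
Before $T$ the gap $G$ exceeds $g/A$, and every jump of $X$ is at most half of that. Hence, for $t\le T$,
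$$
0<G_t\le2Ag,\qquad|X_t|\le(A+2)g.
$$
Optional stopping gives $\E G_T=g$, and so $\E G_T^2\le2Ag^2$. For $z\in E$ we have $\<\vartheta,z\>^2\ge|z|^2/2$ and $|z-\<\vartheta,z\>\vartheta|\le A^{-2}|z|$. By It\^o's isometry,
$$
F\,\E(T-t_j)\le\E(G_T-g)^2\le2Ag^2,\qquad\E|X_T^\perp|^2\le2A^{-4}F\,\E(T-t_j)\le4A^{-3}g^2.
$$
In particular, $\P(T=t_j+\beta)\to0$ as $r\to0$, and $\P(|X_T^\perp|\ge g)\le4A^{-3}$. On $\{G_T\ge Ag\}$ we use $\sqrt{G_T/g}\le A^{-1/2}G_T/g$. Treating separately the events $\{G_T\le g/A\}$ and $\{g/A<G_T<Ag\}$, we find
$$
\E\sqrt{G_T/g}\le2A^{-1/2}+A^{1/2}\big(4A^{-3}+\P(T=t_j+\beta)\big).
$$
Since $|X_T-g\vartheta|\le G_T+|X_T^\perp|$, this yields
\begin{equation}\label{gap}
\limsup_{r\to0}\E|r^{-1}X_T-a_j\theta_{i_j}|^{1/2}\le8A^{-1/2}|a_j|^{1/2}.
\end{equation}

{\it $(iii)$ Case {\rm(b)}.}
Condition on $S^\delta$. On the clock interval $(S^\delta_{t_j},S^\delta_{t_j+\beta}]$, reflect the $\vartheta$-component of the increments of $W$, as in \cite{LR}. Let $X$ be the resulting difference and $G=g-\<\vartheta,X\>$. Stop reflecting when $G$ leaves $(g/A,Ag)$ or the interval ends. Then $X^\perp=0$, and the stopped gap is a positive bounded martingale. The interval has positive length, so the probability of reaching its end tends to zero with $r$. Hence $|X|\le(A+2)g$ and \eqref{gap} hold again.

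{\it $(iv)$ Choice of the parameters.}
The uniform bound holds with $K=(A+2)\sum_j|a_j|$. The $j$-th contribution to $r^{-1}(\tilde Z-Z)-h$ vanishes before $t_j$, is bounded by $(A+3)|a_j|$ on $I_j$, and equals $r^{-1}X_T-a_j\theta_{i_j}$ afterwards. By \eqref{gap},
$$
\limsup_{r\to0}\E\big\|r^{-1}(\tilde Z-Z)-h\big\|_*^{1/2}\le\big(16A^{-1/2}+(A+3)^{1/2}\beta^{1/4}\big)\sum_j|a_j|^{1/2}.
$$
The right-hand side is less than $\vv$ if we take first $A$ large and then $\beta$ small. Neither choice depends on $\delta$.
\end{proof}

\section{Proof of Theorem \ref{thm}}\label{sec3}
From now on the assumptions of case (1) or case (2) of Theorem \ref{thm} hold. In case (2) we fix an admissible exponent $s$. We begin with a bound, valid for all times at once, on the quantities that govern the separation of solutions.

\begin{lemma}\label{mom}
There are constants $C_1\ge1$ and $a,\lambda_0\in(0,1]$ such that the following holds. Put $\mathcal V=\e^{aV}$ in case {\rm(1)} and $\mathcal V(x)=(1+\|x\|^2)^{q/2}$ in case {\rm(2)}. For the solution of \eqref{NS}, set
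$$
\Xi=\sup_{n\ge0}\Big(\sum_{k=0}^nV(w_k)+\int_0^nU(w_t)\,\d t-C_1n\Big).
$$
Then $\E\e^{\lambda_0\Xi}\le C\mathcal V(x)$ in case {\rm(1)}, and $\E\,\Xi^s\le C\mathcal V(x)$ in case {\rm(2)}. In both cases,
\begin{equation}\label{m0}
\sup_{t\ge0}\E\mathcal V(w_t)\le C\mathcal V(x),\qquad\E\int_0^tU(w_u)\,\d u\le C(V(x)+t).
\end{equation}
\end{lemma}

\begin{proof}
We have $\psi'(u)\ge\psi(u)/(2u)$, and $\psi(u)/u$ decreases on $[\e,\infty)$. Since $\|w\|\le\|w\|_1$, it follows that
$$
2\psi'(\e+\|w\|^2)\|w\|_1^2\ge\frac{U(w)\|w\|_1^2}{\e+\|w\|_1^2}\ge U(w)-\sqrt\e.
$$
Also $\|\nabla V\|\le2\ell$, the Hessian of $V$ is bounded, and $\ell(w+g)\le\ell(w)+\ell(g)$. Thus $\Gamma(w,z)=V(w+Qz)-V(w)$ satisfies
\begin{equation}\label{Ga}
|\Gamma(w,z)|\le C|z|\big(\ell(w)+\sqrt{\log(\e+|z|^2)}\big),\qquad|\Gamma(w,z)-\<\nabla V(w),Qz\>|\le C|z|^2.
\end{equation}
It\^o's formula now gives
\begin{equation}\label{ito}
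\d V(w_t)\le\big(-\kappa U(w_t)+C\ell(w_t)\big)\,\d t+\int_{\R^m}\Gamma(w_{t-},z)\,\tilde N(\d t,\d z).
\end{equation}
After localisation, this proves the second bound in \eqref{m0}.

Let $\gamma(t)=3/\kappa+t-k$ for $t\in(k,k+1]$. Integration by parts on each unit interval yields
$$
\sum_{k=1}^nV(w_k)+\frac3\kappa\big(V(w_n)-V(x)\big)=\int_0^nV(w_t)\,\d t+\int_0^n\gamma(t)\,\d V(w_t).
$$
Put $c_\kappa=1+3/\kappa$ and $M_t=\int_0^t\!\int\gamma(u)\Gamma(w_{u-},z)\,\tilde N(\d u,\d z)$. By \eqref{ito} and $V\le U$,
\begin{equation}\label{m1}
\sum_{k=0}^nV(w_k)+\int_0^nU(w_t)\,\d t\le c_\kappa V(x)+M_n+\int_0^n(C\ell-U)(w_t)\,\d t.
\end{equation}

{\it Case {\rm(1)}.} By \eqref{Ga}, $c_\kappa|\Gamma(w,z)|\le C(1+|z|^2+\ell(w)^2)$. Using $\e^y-1-y\le y^2\e^{|y|}$, we can fix $a$ so small that, for all $\gamma\in[0,c_\kappa]$,
\begin{equation}\label{m2}
\int(\e^{a\gamma\Gamma}-1-a\gamma\Gamma)\,\d\nu\le C\ell(w)^2\e^{\ell(w)^2/4}=C\ell(w)^2(\e+\|w\|^2)^{1/4}.
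\end{equation}
The right-hand side is $o(V(w))$ as $\|w\|\to\infty$. The process
$$
\mathcal E_t=\exp\Big(aM_t-\int_0^t\!\!\int(\e^{a\gamma\Gamma}-1-a\gamma\Gamma)\,\d\nu\,\d u\Big)
$$
is a positive local martingale. For $C_1$ large, \eqref{m1} and \eqref{m2} give $\Xi\le c_\kappa V(x)+a^{-1}\log\sup_t\mathcal E_t$. Hence $\P(\Xi>c_\kappa V(x)+y)\le\e^{-ay}$, and we may take $\lambda_0=a/(2c_\kappa)$. By \eqref{ito} and \eqref{m2}, the drift of $\mathcal V(w_t)$ is at most $C-\mathcal V(w_t)$. This gives the first bound in \eqref{m0}.

{\it Case {\rm(2)}.} For $C_1$ large, \eqref{m1} gives $\Xi\le c_\kappa V(x)+\sup_t(M_t-t)$. Recall the maximal inequality
$$
\E\sup_{u\le t}\Big|\int_0^u\!\!\int f\,\d\tilde N\Big|^p\le C_p\,\E\int_0^t\!\!\int|f|^p\,\d\nu\,\d u+C_p\I_{\{p>2\}}\E\Big(\int_0^t\!\!\int f^2\,\d\nu\,\d u\Big)^{p/2},
$$
valid for predictable $f$ and $p>1$; see \cite{MR}. Let $1<p<q$. We apply this inequality separately to the jumps with $|z|\le1$, using the exponent $p\vee2$, and to those with $|z|>1$. Every power of $\ell$ is bounded by a multiple of $U$. So \eqref{Ga} and the second bound in \eqref{m0} yield
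$$
\E\sup_{u\le t}|M_u|^p\le CV(x)\,t^{\max\{1,p/2\}},\qquad t\ge1.
$$
Therefore, for $y\ge1$,
$$
\P\big(\sup_t(M_t-t)>y\big)\le\sum_{k\ge0}\P\Big(\sup_{t\le2^ky}M_t>2^{k-1}y\Big)\le CV(x)\,y^{-\min\{p-1,p/2\}}.
$$
Taking $p$ close to $q$, we obtain $\E\,\Xi^s\le CV(x)^{s\vee1}\le C\mathcal V(x)$. Lastly, the noise contributes at most $C(1+\|w\|)^{q-1}$ to the drift of $\mathcal V(w_t)$. This drift is thus at most $C-\frac{q\kappa}2\mathcal V(w_t)$, and the first bound in \eqref{m0} follows.
\end{proof}

For $x\ne\tilde x$ in $H$ and $\omega,\tilde\omega\in\mathbb D$, define
$$
Y(x,\tilde x,\omega,\tilde\omega)=\e^{-\Lambda(x,\omega)}\frac{\|\Phi(\tilde x,\tilde\omega)-\Phi(x,\omega)\|_{-1}}{\|\tilde x-x\|_{-1}}.
$$
By Lemma \ref{stab}, the synchronous coupling gives $Y\le1$. For nearby points, the reflection makes $Y$ as small as we like.

\begin{proposition}\label{contr}
For all $R,\vv>0$ there is $r_*>0$ with the following property. If $x,\tilde x\in H$, $\|x\|\le R$ and $0<\|\tilde x-x\|_{-1}\le r_*$, then some coupling $(L,\tilde L)$ of two copies of $(L_t)_{t\le1}$ satisfies
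\begin{equation}\label{Y}
\E\,Y(x,\tilde x,L,\tilde L)^{1/2}\le\vv.
\end{equation}
Its law can be chosen as a universally measurable function of $(x,\tilde x)$.
\end{proposition}

\begin{proof}
The triples consisting of $x$, $\tilde x$ and a coupling that satisfies \eqref{Y} form a Borel set. So the last assertion follows from the first by the Jankov-von Neumann selection theorem \cite[Theorem 18.1]{Ke}.

Suppose that the first assertion fails, with $5\vv$ in place of $\vv$. Then there are $x_n$ and $\tilde x_n=x_n+r_n\xi_n$ with $\|x_n\|\le R$, $\|\xi_n\|_{-1}=1$ and $r_n\downarrow0$, for which every coupling has $\E Y^{1/2}>5\vv$. Along a subsequence, $\xi_n\to\xi$ weakly in $H^{-1}$, and $x_n\to x_*$ weakly in $H$, hence strongly in $H^{-1}$. Let $\mathcal R_\omega$ be the response associated with $x_*$.

{\it $(i)$ Choice of finitely many targets.}
Almost every path is rich and $\mathscr H$ is countable. By Proposition \ref{dense}, there are $M\ge R$, functions $h^1,\dots,h^l\in\mathscr H$ and a Borel map $I:\mathbb D\to\{0,\dots,l\}$ such that $\P(I(L)=0)\le\vv$ and
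$$
I(\omega)=i\ge1\quad\Longrightarrow\quad\|\omega\|_\infty\le M\ \text{ and }\ \|\mathcal R_\omega(\xi,h^i)\|_{-1}\le\vv^2.
$$
Apply Proposition \ref{refl} to each $h^i$ with accuracy $\vv C_M^{-1/2}$. Let $K$ be the largest of the resulting constants.

{\it $(ii)$ Removing the dependence on the small jumps.}
The index $I(L)$ depends on the jumps that we wish to reflect, so it cannot be used directly. For bounded continuous $f$ on $\mathbb D$ we have $\E|f(L)-f(L^\delta)|\to0$ as $\delta\to0$. Such functions are dense in $L^1$ of the law of $L$. It follows that $\E|f(L)-\E(f(L)\,|\,L^\delta)|\to0$ for every bounded Borel $f$. Let $I'=I'(L^\delta)$ maximise $i\mapsto\P(I(L)=i\,|\,L^\delta)$. Since $K$ does not depend on $\delta$, we can fix $\delta$ such that
$$
\P(I'\ne I(L))\le\vv(1+K)^{-1/2}.
$$

{\it $(iii)$ The coupling and its cost.}
Let $n$ be large, and first sample $L^\delta$. If $I'=0$, let $Z=\tilde Z$ be an independent copy of $Z^\delta$. If $I'=i\ge1$, sample $(Z,\tilde Z)$ from the coupling of Proposition \ref{refl} with $h=h^i$ and $r=r_n$. Given $L^\delta$, each of $Z$ and $\tilde Z$ has the law of $Z^\delta$. Thus $L=L^\delta+Z$ and $\tilde L=L^\delta+\tilde Z$ form a coupling, and $(L^\delta,L)$ has the same joint law as in $(ii)$.

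By Lemma \ref{stab}, $Y\le1+K$ always, and $Y\le1$ on $\{I'=0\}$. Hence each of the events $\{I'\ne I(L)\}$ and $\{I'=I(L)=0\}$ contributes at most $\vv$ to $\E Y^{1/2}$. On $\{I'=I(L)=i\}$ with $i\ge1$, Lemma \ref{exp} gives
\begin{align*}
Y&\le\vv^2+C_M\|r_n^{-1}(\tilde Z-Z)-h^i\|_*+\|\mathcal R_L(\xi_n-\xi,0)\|_{-1}\\
&\quad+C_M(1+K)\big(\|x_n-x_*\|_{-1}+(1+K)r_n\big).
\end{align*}
The first two terms contribute at most $2\vv$ to $\E Y^{1/2}$. The third depends only on $L$, is at most $2C_M$ when $\|L\|_\infty\le M$, and tends to zero for every path by compactness. The fourth tends to zero too. So $\limsup_n\E Y^{1/2}\le4\vv$, which is a contradiction.
\end{proof}

\begin{remark}
The proof is by compactness, so it gives no explicit dependence of $\lambda$ on $\kappa$. We do not claim that the exponent in case (2) is optimal. Two natural classes of noise remain outside the theorem. Compound Poisson processes do not satisfy $({\bf H}_2)$, and $\alpha$-stable processes with $\alpha\le1$ lack the moments used in Lemma \ref{mom}.
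\end{remark}

\begin{example}\label{exa}
Take $m=4$ and $\mathcal Z_0=\{\pm(1,0),\pm(1,1)\}$.

(1) Let the components of $L$ be independent and symmetric, each with L\'evy measure
$$
|z|^{-1-\alpha}\I_{\{|z|\le1\}}\,\d z\quad(0<\alpha<2)\qquad\text{or}\qquad\sum_{n\ge1}n(\delta_{2^{-n}}+\delta_{-2^{-n}}).
$$
The truncated second moment divided by $r^2$ is of order $r^{-\alpha}$ or $\log(1/r)$, respectively. So \eqref{NS} mixes exponentially fast for every $\kappa>0$. The same is true if the components are independent driftless subordinators with L\'evy measure $\sum_nn\delta_{2^{-n}}$.

(2) Let $L$ be symmetric $\alpha$-stable with $1<\alpha<2$, and suppose that its spectral measure is not concentrated on a hyperplane. Then \eqref{F} holds for any basis chosen from the support of that measure. The invariant measure is unique, and the mixing rate is $O(t^{-s})$ for every $s<\alpha-1$.
\end{example}

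It remains to pass from the local estimate \eqref{Y} to arbitrary initial data. We follow the usual scheme of repeated coupling attempts; see \cite[Chapter 3]{KS}.

\begin{proof}[Proof of Theorem $\ref{thm}$]
Choose $R$ such that $V(w)>4C_1$ whenever $\|w\|>R$. Define $\vv$ by $\frac32\log(1/\vv)=C_0C_1+1$, and let $r_*$ be given by Proposition \ref{contr}. A radius $\varrho\le\frac12(1\wedge r_*)$ will be fixed in step $(ii)$.

{\it $(i)$ Construction.}
We build solutions $w,\tilde w$ starting from $x,\tilde x$, one unit of time after another, and write $r_k=\|\tilde w_k-w_k\|_{-1}$. The construction alternates between two phases.
\begin{itemize}
\item In a \emph{waiting phase} the two noises have the same increments. The phase ends at the first integer time $k$ with $\|w_k\|\vee\|\tilde w_k\|\le\varrho$.
\item In an \emph{attempt}, step $k$ uses the coupling of Proposition \ref{contr} if $\|w_k\|\le R$ and $r_k>0$, and the synchronous coupling otherwise. The attempt fails at the first integer time $k$ with $r_k>r_*$.
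\end{itemize}
We start with a waiting phase. Given the joint past at an integer time, each noise has the law of $L$ on the next unit interval. Hence both processes solve \eqref{NS}, and Lemma \ref{mom} applies to each of them from any integer-valued stopping time. Let $\Xi$ and $\tilde\Xi$ be the corresponding variables. The choice of $R$ implies
\begin{equation}\label{count}
\#\{0\le k<n:\|w_k\|>R\}\le(n+\Xi)/4,
\end{equation}
and likewise for $\tilde w$.

{\it $(ii)$ A single attempt.}
Count time from the beginning of the attempt, and let $\sigma\le\infty$ be its failure time. Let $Y_k$ be the value of $Y$ at step $k$, with $Y_k=0$ if $r_k=0$. Put $A_n=\#\{0\le k<n:\|w_k\|\le R\}$. By \eqref{Y} and Lemma \ref{stab}, the process $\vv^{-A_n}\prod_{k<n}Y_k^{1/2}$, stopped at $\sigma$, is a non-negative supermartingale starting from $1$. Write its supremum as $\e^\Theta$, so that $\P(\Theta>y)\le\e^{-y}$.

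By \eqref{count}, $A_n\ge(3n-\Xi)/4$. Therefore, for all finite $n\le\sigma$,
\begin{equation}\label{att}
r_n\le2\varrho\,\e^{C_0(C_1n+\Xi)}\e^{2\Theta}\vv^{2A_n}\le2\varrho\,\e^{-n+C_2(\Xi+\Theta)},
\end{equation}
where $C_2=C_0+2+\log(1/\vv)$. On $\{\sigma<\infty\}$ this gives
$$
\sigma+\log\frac{r_*}{2\varrho}\le C_2(\Xi+\Theta).
$$
The tails of $\Xi+\Theta$ are bounded uniformly over initial data in the unit ball. So we can fix $\varrho$ such that $\P(\sigma<\infty)\le1/2$ for every attempt.

{\it $(iii)$ The following waiting phase.}
By \eqref{small}, there are an integer $n_0$ and $\eta>0$ such that a solution starting in $\{\|w\|\le R\}$ lies in $\{\|w\|\le\varrho\}$ at time $n_0$, provided that the noise stays below $\eta$ until then. By $({\bf H}_3)$ and the independence of increments, this event has some probability $p_0>0$.

Suppose that the attempt fails, and let $\tau$ be the end of the next waiting phase. During that phase, begin a trial at the first integer time at which both norms are at most $R$. Begin each further trial at the first such time at least $n_0$ later than the previous one. Given the past, each trial is the last with probability at least $p_0$. So the number $\mathcal N$ of trials satisfies $\P(\mathcal N>j)\le(1-p_0)^j$; we set $\mathcal N=0$ if $\sigma=\infty$.

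Both norms are at most $R$ at no more than $n_0\mathcal N$ integer times in $[\sigma,\tau)$. By \eqref{count}, every integer $n\in[\sigma,\tau]$ thus satisfies
$$
n-\sigma-(2n+\Xi+\tilde\Xi)/4\le n_0\mathcal N.
$$
Put $\chi=2C_2(\Xi+\Theta)+\Xi+\tilde\Xi+2n_0\mathcal N$. Together with \eqref{att}, we have shown that
\begin{equation}\label{cyc}
\tau\le\chi\ \text{ on }\{\sigma<\infty\},\qquad r_n\le\e^{\chi-n}\ \text{ for all }n\text{ on }\{\sigma=\infty\}.
\end{equation}
The same argument with $\sigma=0$ bounds the length of the initial waiting phase by $\Xi+\tilde\Xi+2n_0\mathcal N$.

{\it $(iv)$ Summation over the attempts.}
Return to the original clock. Let $\tau_j$ be the starting time of the $j$-th attempt, with $\tau_j=\infty$ if there is none, and let $\chi_j$ be its variable $\chi$. Then $\P(\tau_j<\infty)\le2^{1-j}$, so there is a last attempt $j_*$. By \eqref{cyc}, the variable $\mathcal T=\tau_{j_*}+\chi_{j_*}$ satisfies $1\wedge r_n\le\e^{\mathcal T-n}$ for all $n$. Hence
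\begin{equation}\label{WT}
\mathcal W(P_n(x,\cdot),P_n(\tilde x,\cdot))\le\e^{-n/2}+\P(\mathcal T>n/2).
\end{equation}

In case (1), Lemma \ref{mom} bounds an exponential moment of $\chi_j$, uniformly in the past at $\tau_j$. We can therefore choose $\lambda_1>0$ so small that the conditional expectation of $\e^{\lambda_1\chi_j}$ is at most $5/4$, and that $\E\e^{\lambda_1\tau_1}\le C(\mathcal V(x)+\mathcal V(\tilde x))$. The conditional expectation of $\e^{\lambda_1(\tau_{j+1}-\tau_j)}\I_{\{\tau_{j+1}<\infty\}}$ is then at most $\frac12+\frac14$. Consequently,
$$
\E\e^{\lambda_1\mathcal T}\le\sum_{j\ge1}\E\big(\e^{\lambda_1(\tau_j+\chi_j)}\I_{\{\tau_j<\infty\}}\big)\le\frac54\sum_{j\ge1}\Big(\frac34\Big)^{j-1}\E\e^{\lambda_1\tau_1}\le C(\mathcal V(x)+\mathcal V(\tilde x)).
$$
In case (2), we have $\mathcal T\le\tau_1+\sum_j\chi_j\I_{\{\tau_j<\infty\}}$ and $\E(\chi_j^s\I_{\{\tau_j<\infty\}})\le C2^{-j}$. Minkowski's inequality if $s\ge1$, or subadditivity if $s<1$, gives $\E\mathcal T^s\le C(\mathcal V(x)+\mathcal V(\tilde x))$. Inserting these bounds into \eqref{WT}, we obtain
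\begin{equation}\label{fin}
\mathcal W(P_n(x,\cdot),P_n(\tilde x,\cdot))\le C(\mathcal V(x)+\mathcal V(\tilde x))\times
\begin{cases}\e^{-\lambda n}&\text{in case (1)},\\(1+n)^{-s}&\text{in case (2)},\end{cases}
\end{equation}
where $\lambda=\frac12(1\wedge\lambda_1)$.

{\it $(v)$ The invariant measure.}
By \eqref{m0} and the compactness of the embedding $H^1\subset H$, the measures $T^{-1}\int_0^TP_t(0,\cdot)\,\d t$, $T\ge1$, are tight on $H$. Let $\mu$ be a limit point as $T\to\infty$; then $\mu(\mathcal V)<\infty$ by \eqref{m0}. If $f$ is bounded and Lipschitz for $\|\cdot\|_{-1}$, then $P_tf$ is continuous on $H$ by Lemma \ref{stab}. Such functions determine measures on $H$, so the Krylov-Bogoliubov argument shows that $\mu$ is invariant.

Write $t=n+u$ with $0\le u<1$. Integrate \eqref{fin} against $P_u(x,\cdot)\otimes\mu$, using the convexity of $\mathcal W$ and \eqref{m0}. Since $V(x)\le\e+\|x\|^2$ and $a\le1$, this gives the two estimates of Theorem \ref{thm}. They hold for every $x\in H$, so $\mu$ is the only invariant probability measure.
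\end{proof}

\begin{thebibliography}{99}

\bibitem{BLW} Bao, J., Liu, Y. and Wang, J.: Ergodicity of conditional McKean-Vlasov jump diffusions, arXiv preprint, September 2025.

\bibitem{BG} Brezis, H. and Gallou\"et, T.: Nonlinear Schr\"odinger evolution equations, {\it Nonlinear Anal.}, {\bf 4} (1980), 677--681.

\bibitem{DX} Dong, Z. and Xie, Y.: Ergodicity of stochastic 2D Navier-Stokes equation with L\'evy noise, {\it J. Differential Equations}, {\bf 251} (2011), 196--222.

\bibitem{DXZ} Dong, Z., Xu, L. and Zhang, X.: Invariant measures of stochastic 2D Navier-Stokes equations driven by $\alpha$-stable processes, {\it Electron. Commun. Probab.}, {\bf 16} (2011), 678--688.

\bibitem{HM1} Hairer, M. and Mattingly, J.C.: Ergodicity of the 2D Navier-Stokes equations with degenerate stochastic forcing, {\it Ann. of Math.}, {\bf 164} (2006), 993--1032.

\bibitem{HM2} Hairer, M. and Mattingly, J.C.: Spectral gaps in Wasserstein distances and the 2D stochastic Navier-Stokes equations, {\it Ann. Probab.}, {\bf 36} (2008), 2050--2091.

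\bibitem{JS} Jacod, J. and Shiryaev, A.N.: {\it Limit Theorems for Stochastic Processes}, 2nd ed., Springer, Berlin, 2003.

\bibitem{Ke} Kechris, A.S.: {\it Classical Descriptive Set Theory}, Springer, New York, 1995.

\bibitem{KNS} Kuksin, S., Nersesyan, V. and Shirikyan, A.: Exponential mixing for a class of dissipative PDEs with bounded degenerate noise, {\it Geom. Funct. Anal.}, {\bf 30} (2020), 126--187.

\bibitem{KS} Kuksin, S. and Shirikyan, A.: {\it Mathematics of Two-Dimensional Turbulence}, Cambridge University Press, Cambridge, 2012.

\bibitem{LMW} Liang, M., Majka, M.B. and Wang, J.: Exponential ergodicity for SDEs and McKean-Vlasov processes with L\'evy noise, {\it Ann. Inst. Henri Poincar\'e Probab. Stat.}, {\bf 57} (2021), 1665--1701.

\bibitem{LR} Lindvall, T. and Rogers, L.C.G.: Coupling of multidimensional diffusions by reflection, {\it Ann. Probab.}, {\bf 14} (1986), 860--872.

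\bibitem{MR} Marinelli, C. and R\"ockner, M.: On maximal inequalities for purely discontinuous martingales in infinite dimensions, in: {\it S\'eminaire de Probabilit\'es XLVI}, Lecture Notes in Math., vol. {\bf 2123}, Springer, Cham, 2014, 293--315.

\bibitem{MP} Mattingly, J.C. and Pardoux, \'E.: Malliavin calculus for the stochastic 2D Navier-Stokes equation, {\it Comm. Pure Appl. Math.}, {\bf 59} (2006), 1742--1790.

\bibitem{PZZ} Peng, X., Zhai, J. and Zhang, T.: Ergodicity for 2D Navier-Stokes equations with a degenerate pure jump noise, arXiv preprint, 2024.

\bibitem{Sato} Sato, K.: {\it L\'evy Processes and Infinitely Divisible Distributions}, Cambridge University Press, Cambridge, 1999.

\bibitem{Wang} Wang, J.: $L^p$-Wasserstein distance for stochastic differential equations driven by L\'evy processes, {\it Bernoulli}, {\bf 22} (2016), 1598--1616.

\end{thebibliography}
\end{document}
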